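\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\omin}{\otimes_{\min}}

\title{On $K$-homology, Asymptotic Morphisms and the Failure of Excision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a separable $C^*$-algebra. We show that the natural map from Kasparov's $K$-homology $KK(A,\C)$ to the Connes--Higson group $E(A,\C)$ need be neither injective nor surjective. An asymptotic morphism can have an index map that belongs to no abstract elliptic operator, and $K$-homology is not half-exact. As an application, Kasparov's representation ring $KK^G(\C,\C)$ fails to map onto $E_G(\C,\C)$ for an explicit linear group and for a hyperbolic group.
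\end{abstract}

\maketitle

\section{Introduction.}

Let $A$ be a separable $C^*$-algebra. An index map $K_0(A)\to\Z$ can be obtained from an abstract elliptic operator, that is, a cycle for the $K$-homology group $K^0(A)=KK(A,\C)$. It can also be obtained from an asymptotic morphism, that is, a cycle for $E^0(A)=E(A,\C)$. Trout \cite{Trout} uses the second method to compute indices by composing maps, with no need for the Kasparov product. For nuclear $A$ the two methods are equivalent, since the comparison map $\kappa:K^*(A)\to E^*(A)$ is then an isomorphism. We prove that in general they are not.
\begin{enumerate}
\item[a.)] There is a separable $C^*$-algebra $D$, isomorphic to $\C$ in $E$-theory, over which every abstract elliptic operator has zero index map. So $\kappa:K^0(D)\to E^0(D)\cong\Z$ is the zero map (Theorem \ref{thm:D}).
\item[b.)] There is an extension of one contractible $C^*$-algebra by another which has nonzero $K$-homology. So $K$-homology is not half-exact, and $\kappa$ is not injective (Corollary \ref{cor:N}).
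\item[c.)] For $G=(\Z^6\rtimes SL_3(\Z))\times\Z$, and for some hyperbolic group $G$, the cokernel of the ring homomorphism $KK^G(\C,\C)\to E_G(\C,\C)$ has uncountable rank (Theorem \ref{thm:groups}).
\end{enumerate}

In Section 3 we measure how often the finite-dimensional representations of a Kazhdan group occur in an extension by the compact operators. These multiplicities are nonnegative, and we prove that their rate of growth depends only on the $E$-theory class of the extension. In Section 4 we let the multiplicities grow faster than the dimensions, which no $K$-homology class can match. Section 5 treats groups.

Skandalis \cite{Sk88,Sk91} used property (T) to show that the bifunctor $KK(A,B)$ is not half-exact, and $E$-theory was constructed to repair this \cite{Higson,CH}. His examples need a coefficient algebra $B$, and to our knowledge the case $B=\C$ had remained undecided. The extensions we use are variants of Wassermann's non-invertible extension \cite{Wa}. The idea of counting multiplicities in them is due to Manuilov and Thomsen \cite{MT}, who obtained an extension with no inverse up to homotopy; see also \cite{Farah}. Kazhdan projections that vanish in a minimal tensor product or reduced crossed product are used in \cite{Sk88,Oz,HLS}. Central characters tending to $1$ were used against lifting properties by Ioana, Spaas and Wiersma \cite{ISW}. What is new here is the $E$-theory invariance of the multiplicities, and the use of their growth to obtain conclusions with scalar coefficients.

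\section{Extensions and Kazhdan projections.}

This section fixes notation and records the standard results we need. References are \cite{Bl,GHT} for $KK$-theory and $E$-theory and \cite{BHV} for property (T).

Write $\K\subset\LL(H)$ for the compact operators on a separable infinite-dimensional Hilbert space, and $\Q=\LL(H)/\K$. Put $CA=C_0([0,1),A)$ and $SA=C_0((0,1),A)$. The odd groups are $K^1(A)=KK(SA,\C)$ and $E^1(A)=E(SA,\C)$, and we identify $\K$ with $\C$ in both theories. Products are written as compositions. The mapping cone of a $*$-homomorphism $q:X\to A$ is
$$C_q=\{(x,f)\in X\oplus CA: q(x)=f(0)\}.$$
Let $j:SA\to C_q$ be the inclusion. If $q$ is onto with kernel $J$, let $\iota:J\to C_q$ be given by $\iota(x)=(x,0)$.

\begin{proposition}[\cite{Ka81,CS,CH}; see \cite{Bl}]\label{prop:std}
The following hold for separable $C^*$-algebras.
\begin{enumerate}
\item[i.)] There is a functor $\kappa:KK\to E$ which respects the classes of $*$-homomorphisms. It is bijective on $KK(A,B)$ when $A$ is nuclear.
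\item[ii.)] Tensoring with an algebra $B$ defines a functor on $KK$ for the minimal tensor product, and a functor on $E$ for the maximal tensor product. Both are natural in $B$.
\item[iii.)] For any $q:X\to A$, the sequences $K^0(A)\to K^0(X)\to K^0(C_q)$ and $E^0(X)\to E^0(C_q)\to E^1(A)$ are exact.
\item[iv.)] $E$-theory is half-exact in each variable. For any extension $0\to J\to X\to A\to0$ the map $\iota$ is invertible in $E$-theory, and the class $[X]=\iota^{-1}\circ j\in E(SA,J)$ is natural for morphisms of extensions.
\end{enumerate}
\end{proposition}

A $*$-homomorphism $\phi:A\to\Q$, not necessarily unital, determines an extension of $A$ by $\K$, namely
$$X_\phi=\{(T,a)\in\LL(H)\oplus A: T+\K=\phi(a)\}.$$
Write $[\phi]=[X_\phi]\in E^1(A)$. Then $[\phi\oplus\phi']=[\phi]+[\phi']$. By Kasparov's description of $K^1(A)$ as the group of invertible extensions \cite{Ka81}, every element of $\kappa(K^1(A))$ has the form $[\phi]$.

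Let $\Gamma$ be a countable group with property (T). Its full $C^*$-algebra contains the \emph{Kazhdan projection} $p$, which acts in each unitary representation as the projection onto the invariant vectors \cite{AW}.

\begin{definition}
A \emph{Kazhdan system} consists of a countable group $\Gamma$ with property (T), pairwise inequivalent irreducible unitary representations $\pi_1,\pi_2,\dots$ of $\Gamma$ of finite dimensions $d_1,d_2,\dots$, and a closed ideal $I\subset C^*(\Gamma)$ such that
\begin{enumerate}
\item[i.)] $\pi_n(I)\neq0$ for every $n$;
\item[ii.)] $\|\pi_n(a)\|\to0$ for every $a\in I$.
\end{enumerate}
Its \emph{algebra} is $A=C^*(\Gamma)/I$.
\end{definition}

\begin{example}\label{ex:G}
Let $\Gamma$ be the group of integer matrices
$$\begin{pmatrix}1&x^t&z\\0&g&y\\0&0&1\end{pmatrix},\qquad g\in SL_3(\Z),\quad x,y\in\Z^3,\quad z\in\Z.$$
The subgroups $\{y=0,z=0\}$ and $\{x=0,z=0\}$ are isomorphic to $\Z^3\rtimes SL_3(\Z)$, which has property (T). Each element of the central subgroup $Z=\{g=1,\ x=y=0\}\cong\Z$ is a commutator of an element of the first with an element of the second. So each element of $\Gamma$ is a product of six elements of these two subgroups. Every affine isometric action of $\Gamma$ on a Hilbert space therefore has bounded orbits, and $\Gamma$ has property (T).

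Reduce $\Gamma$ modulo $n+1$, and induce the character $z\mapsto e^{2\pi iz/(n+1)}$ from the image of $Z$ to the resulting finite group. Let $\pi_n$ be an irreducible constituent. Then $Z$ acts in $\pi_n$ by this character. These characters are distinct, nontrivial, and tend to $1$ pointwise. Let $I$ be the ideal generated by the elements $u_z-1$ for $z\in Z$. We obtain a Kazhdan system whose algebra is $C^*(G_0)$, where
$$G_0=\Gamma/Z\cong\Z^6\rtimes SL_3(\Z).$$
\end{example}

Given a Kazhdan system, let $B=\prod_nM_{d_n}(\C)$, with coordinate maps $\rho_n$. For an element $x$ of a tensor product $X\otimes B$, we call
$$x_n=(\id\otimes\rho_n)(x)\in X\otimes M_{d_n}(\C)$$
its \emph{components}. The complex conjugate representations $\bar\pi_n$ together define a homomorphism $\bar\pi:\Gamma\to U(B)$. Let $B_0\subset B$ be the separable unital $C^*$-algebra generated by its range. Let
$$\hat P\in C^*(\Gamma)\omax B_0$$
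be the image of $p$ under $g\mapsto u_g\otimes\bar\pi(g)$, and let $P$ be the image of $\hat P$ in $A\omax B$.

\begin{lemma}\label{lem:P}
For any representation $\sigma$ of $C^*(\Gamma)$, the rank of $(\sigma\otimes\rho_n)(\hat P)$ is the multiplicity of $\pi_n$ in $\sigma$. Moreover $P_n=0$ for all $n$.
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is unital. Then $(\sigma\otimes\rho_n)(\hat P)$ projects onto the invariant vectors of $\sigma\otimes\bar\pi_n$, which are the intertwiners from $\pi_n$ to $\sigma$. Now take $\sigma$ to come from a faithful representation of $A$. Since $\sigma(I)=0$ and $\pi_n(I)\ne0$, the multiplicity is zero, and so $P_n=0$.
\end{proof}

For a sequence $m=(m_n)$ of nonnegative integers, let $\sigma_m$ be the direct sum of $m_n$ copies of $\pi_n$, for all $n$, and of the zero representation on $\ell^2$. Condition ii.) gives $\sigma_m(I)\subset\K$. So $\sigma_m$ induces a $*$-homomorphism
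$$\phi_m:A\to\Q.$$

\section{The Multiplicity of an Extension.}

\noindent\textbf{Standing Assumptions.} In this section and the next, a Kazhdan system is fixed, and $A$, $B$, $B_0$, $P$ and $\phi_m$ are as above.

\medskip

Define the abelian group
$$\M=\prod_{n}\Z\Big/\big\{(k_n):\ \sup_n|k_n|/d_n<\infty\big\}.$$
It is torsion-free. It is also divisible, because bounded sequences are zero in it. The sequences $(\lfloor n^t\rfloor d_n)$ for $t>0$ are distinct in $\M$, so $\M$ is a rational vector space of dimension $2^{\aleph_0}$.

We will use repeatedly that the maximal tensor product preserves short exact sequences.

\begin{lemma}\label{lem:lift}
Let $0\to J\to X\to A\to0$ be an extension, where $J$ is $\K$ or $\K\oplus\K$. Then $P$ lifts to a projection in $X\omax B$.
\end{lemma}

\begin{proof}
Let $(e_N)$ be an approximate unit of finite rank projections for $J$. Since $e_NJe_N$ is finite-dimensional, taking components identifies $J\otimes B$ with the algebra of bounded sequences $x_n\in J\otimes M_{d_n}(\C)$ such that
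$$\lim_{N\to\infty}\ \sup_n\|x_n-(e_N\otimes1)x_n(e_N\otimes1)\|=0.$$
This description shows that $yxy\in J\otimes B$ whenever $y\in J\otimes B$ and $x$ is any bounded sequence with $x_n\in J\otimes M_{d_n}(\C)$.

Let $h\in X\omax B$ be a self-adjoint lift of $P$. Since $P_n=0$, each $h_n$ lies in $J\otimes M_{d_n}(\C)$ and so is compact. Its spectral projection $r_n$ for the interval $(1/2,\infty)$ has finite rank and lies in the same algebra.

Choose continuous functions $f,g:\mathbb R\to[0,1]$ such that $f=0$ on $(-\infty,1/3]$, $f=1$ on $[2/3,\infty)$, $g=1$ on $[1/3,2/3]$ and $g(0)=g(1)=0$. Then $g(P)=0$, so $g(h)\in J\otimes B$. The elements $x_n=r_n-f(h_n)$ satisfy $x_n=g(h_n)x_ng(h_n)$. Hence they are the components of a self-adjoint element $x\in J\otimes B$.

Put $R=f(h)+x$. This is a self-adjoint lift of $f(P)=P$ with components $r_n$. The element $R^2-R$ lies in $J\otimes B$ and all its components vanish, so it is zero.
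\end{proof}

Let $\phi:A\to\Q$ be a $*$-homomorphism. By Lemma \ref{lem:lift} applied to $X_\phi$, the projection $(\phi\otimes\id)(P)$ lifts to a projection $R\in\LL(H)\omax B$. The components of any such $R$ are compact projections, so they have finite rank.

\begin{definition}
The \emph{multiplicity} of $\phi$ is the class $\mu(\phi)\in\M$ of the sequence $(\rank R_n)$.
\end{definition}

\begin{lemma}\label{lem:mu}
The multiplicity does not depend on the choice of $R$. It satisfies $\mu(\phi\oplus\phi')=\mu(\phi)+\mu(\phi')$ and $\mu(\phi_m)=m$.
\end{lemma}

\begin{proof}
Let $R'$ be a second choice. Then $R-R'\in\K\otimes B$, so there are $N$ and $y\in M_N(\C)\otimes B$ with $\|R-R'-y\|<1$. No nonzero vector in the range of $R_n$ can be killed by both $R'_n$ and $y_n$. Therefore
$$\rank R_n\le\rank R_n'+\rank y_n\le\rank R'_n+Nd_n,$$
and the same holds with $R$ and $R'$ interchanged.

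Additivity follows by taking the direct sum of two lifts. For $\phi_m$, use the image of $\hat P$ under $\sigma_m\otimes\id$ and apply Lemma \ref{lem:P}.
\end{proof}

\begin{theorem}\label{thm:inv}
If $[\phi]=[\phi']$ in $E^1(A)$, then $\mu(\phi)=\mu(\phi')$.
\end{theorem}

\begin{proof}
Form the extension $0\to\K\oplus\K\to Y\to A\to0$, where
$$Y=\{(T,T',a): T+\K=\phi(a),\ T'+\K=\phi'(a)\}.$$
It maps to $X_\phi$ and to $X_{\phi'}$, and on the ideals these maps are the two projections $\pr_1,\pr_2:\K\oplus\K\to\K$. By naturality,
$$(\pr_1-\pr_2)\circ[Y]=[\phi]-[\phi']=0.$$
By parts iii.) and iv.) of Proposition \ref{prop:std}, there is a class $z\in E^0(Y)$ whose restriction to $\K\oplus\K$ is $\pr_1-\pr_2$.

By Lemma \ref{lem:lift}, lift $P$ to a projection $R\in Y\omax B$. Each component $R_n$ is a pair of finite rank projections, of ranks $k_n$ and $k'_n$ say. The two maps $Y\to\LL(H)$ carry $R$ to lifts of $(\phi\otimes\id)(P)$ and $(\phi'\otimes\id)(P)$. So $(k_n)$ represents $\mu(\phi)$ and $(k_n')$ represents $\mu(\phi')$.

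The algebra $Y\omax B$ is the inductive limit of the algebras $Y\omax B_1$, taken over the separable unital subalgebras $B_1\subset B$. Hence $[R]$ is the image of a class $r\in K_0(Y\omax B_1)$ for one such $B_1$. Apply $z$, using the maximal tensor product, and write
$$(z\otimes1)_*(r)=[q]-[q']\in K_0(B_1)$$
with $q$ and $q'$ projections in $M_N(B_1)$. Naturality with respect to $\rho_n$ gives, in $K_0(M_{d_n}(\C))=\Z$,
$$\rank\rho_n(q)-\rank\rho_n(q')=(z\otimes1)_*[R_n]=k_n-k_n'.$$
The left side has absolute value at most $Nd_n$, and $N$ does not depend on $n$.
\end{proof}

\section{$K$-homology and $E$-theory.}

\begin{theorem}\label{thm:coker}
The cokernel of $\kappa:K^1(A)\to E^1(A)$ admits a homomorphism onto $\M$ which sends $[\phi_m]$ to $m$. In particular, if $m_n/d_n$ is unbounded, then no nonzero multiple of $[\phi_m]$ comes from $K$-homology.
\end{theorem}

\begin{proof}
The differences $[\phi]-[\phi']$ form a subgroup $S\subset E^1(A)$ which contains $\kappa(K^1(A))$. Suppose that $[\phi_1]-[\phi_1']=[\phi_2]-[\phi_2']$. Then $[\phi_1\oplus\phi_2']=[\phi_2\oplus\phi_1']$. By Theorem \ref{thm:inv} and Lemma \ref{lem:mu}, the formula
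$$[\phi]-[\phi']\longmapsto\mu(\phi)-\mu(\phi')$$
therefore defines a homomorphism $S\to\M$. It is onto, since every integer sequence is a difference of two nonnegative ones.

Let $x\in\kappa(K^1(A))$. Then $x=[\psi]$ and $-x=[\psi']$ for some $\psi$ and $\psi'$, so $\mu(\psi)+\mu(\psi')=0$. Both terms are represented by sequences of ranks, which are nonnegative. The sum of these sequences is $O(d_n)$, so each of them is. Thus $\mu(\psi)=0$.

We obtain a surjection $S/\kappa(K^1(A))\to\M$. It extends to the whole cokernel because $\M$ is divisible. The last assertion holds because $\M$ is torsion-free.
\end{proof}

The extension $\phi_m$ is block diagonal, so its own index map $K_1(A)\to\Z$ is zero. Passing to a mapping cone makes the difference between the two theories visible to indices. Take
$$m_n=nd_n,$$
let $q:X_{\phi_m}\to A$ be the quotient map, and put $D=C_q$. Let $e\in K_0(D)$ be the image under $\iota:\K\to D$ of the class of a rank one projection. As in index theory over $C^*$-algebras, we allow operators with coefficients in an algebra $F$.

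\begin{theorem}\label{thm:D}
Let $F$ be a separable unital $C^*$-algebra.
\begin{enumerate}
\item[i.)] The map $\iota:\K\to D$ is invertible in $E$-theory. Hence $K_0(D)=\Z e$, and $z\mapsto z_*(e)$ is an isomorphism $E(D,F)\cong K_0(F)$.
\item[ii.)] For every $\zeta\in KK(D,F)$, the index $\zeta_*(e)$ is annihilated by every tracial state on $F$.
\end{enumerate}
In particular $\kappa:K^0(D)\to E^0(D)\cong\Z$ is zero, and $\kappa:KK(D,F)\to E(D,F)$ is not onto whenever $F$ has a tracial state.
\end{theorem}

\begin{proof}
Part i.) follows from Proposition \ref{prop:std}.

For part ii.), write $X=X_{\phi_m}$. Let $R\in X\omin B_0$ be the image of $\hat P$ under the $*$-homomorphism
$$C^*(\Gamma)\to X,\qquad a\mapsto(\sigma_m(a),a+I).$$
By Lemma \ref{lem:P}, each $R_n$ is a projection of rank $m_n$ in $\K\otimes M_{d_n}(\C)$. So all components of $(q\otimes\id)(R)\in A\omin B_0$ vanish. The representation $\bigoplus_n\rho_n$ of $B_0$ is faithful, so the minimal norm is the supremum of the norms of the components. Hence $(q\otimes\id)(R)=0$.

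The map $s:X\to D$ given by $s(x)=(x,\,t\mapsto(1-t)q(x))$ is completely positive, so $s\otimes\id$ is defined on the minimal tensor product. Under the inclusion
$$D\omin B_0\subset(X\omin B_0)\oplus C(A\omin B_0),$$
the element $\tilde R=(s\otimes\id)(R)$ is $(R,0)$. Thus $\tilde R$ is a projection in $D\omin B_0$. Its $n$th component is $(\iota\otimes\id)(R_n)$, which has class $m_ne$.

Now apply $\zeta$, using the minimal tensor product, and write
$$(\zeta\otimes1)_*[\tilde R]=[r]-[r']\in K_0(F\omin B_0)$$
with $r$ and $r'$ projections in $M_N(F\omin B_0)$. Naturality with respect to $\rho_n$ gives
$$m_n\,\zeta_*(e)=[r_n]-[r'_n]\in K_0(F),$$
where $r_n$ and $r'_n$ are projections in $M_{Nd_n}(F)$. If $\tau$ is a tracial state on $F$, then
$$nd_n\,|\tau(\zeta_*(e))|\le Nd_n\qquad\text{for all }n.$$
So $\tau(\zeta_*(e))=0$.

The last assertions follow from i.) and ii.), since $\tau[1_F]=1$.
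\end{proof}

Houghton-Larsen and Thomsen \cite{HT} identify $KK$-theory with the homotopy classes of completely positive asymptotic morphisms between stabilized suspensions. So the generator of $E^0(D)$ is an asymptotic morphism with values in the suspension of $\K$ that is not homotopic to a completely positive one.

\begin{corollary}\label{cor:N}
There is an extension of separable $C^*$-algebras
$$0\longrightarrow C\K\longrightarrow N\longrightarrow SCA\longrightarrow0,$$
whose ideal and quotient are contractible, and a $*$-homomorphism $N\to\K$ whose class in $K^0(N)$ has infinite order. Consequently $K$-homology is not half-exact, and $\kappa:K^0(N)\to E^0(N)=0$ is not injective.
\end{corollary}

\begin{proof}
Let $N$ be the mapping cone of $\iota$, that is,
$$N=\{f\in CD: f(0)\in\iota(\K)\}.$$
Since $D/\iota(\K)\cong CA$, composition with the quotient map gives a surjection $N\to SCA$ with kernel $C\K$. Both $C\K$ and $SCA$ are contractible, so $E^0(N)=0$ by half-exactness.

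Evaluation at $0$ is a $*$-homomorphism $N\to\K$, and the sequence
$$K^0(D)\xrightarrow{\ \iota^*\ }K^0(\K)\longrightarrow K^0(N)$$
is exact. The first map sends $\zeta$ to $\zeta_*(e)\in\Z=K^0(\K)$, so it is zero by Theorem \ref{thm:D}. Hence the second map is injective. Thus $K^0(N)\neq0$, although $K^0(SCA)=K^0(C\K)=0$.
\end{proof}

\section{Representation Rings of Discrete Groups.}

We now apply Theorem \ref{thm:coker} to the equivariant theories of Kasparov \cite{Ka88} and of Guentner, Higson and Trout \cite{GHT}. For a countable group $G$ there is a comparison map
$$\kappa_G:KK^G_i(\C,\C)\to E_G^i(\C,\C),\qquad i=0,1.$$
In degree zero it is a ring homomorphism defined on Kasparov's representation ring. The next lemma is a part of the standard dual Green--Julg argument.

\begin{lemma}\label{lem:descent}
The cokernel of $\kappa_G$ maps onto the cokernel of $\kappa:K^i(C^*(G))\to E^i(C^*(G))$.
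\end{lemma}

\begin{proof}
Let $F$ be an algebra with trivial action. Descent for the maximal crossed product, followed by the trivial character of $G$, gives a map
$$d:E_G^i(\C,F)\to E^i(C^*(G),F).$$
It is natural with respect to $E$-theory classes in the variable $F$. By the universal property of $KK^G$ \cite{Th}, it agrees under the comparison maps with the same construction in $KK$-theory. So $d$ carries the range of $\kappa_G$ into the range of $\kappa$, and it suffices to show that $d$ is onto when $F=\C$.

Let $\K_G=\K(\ell^2G)$, with matrix units $e_{g,h}$ and with $G$ acting by conjugation with the left regular representation $\lambda$. It is equivariantly Morita equivalent to $\C$. The formula
$$e_{g,h}\longmapsto e_{g,h}\otimes u_{g^{-1}h}$$
defines an equivariant $*$-homomorphism $\K_G\to\K_G\otimes C^*(G)$, where the action on $C^*(G)$ is trivial. Let $\delta\in E_G(\C,C^*(G))$ be its class.

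Write $v_s$ for the canonical unitaries of a crossed product. We identify $\K_G\rtimes G$ with $\K_G\otimes C^*(G)$ by $kv_s\mapsto k\lambda_s\otimes u_s$. Then $e_{1,1}\otimes u_s$ corresponds to $e_{1,s}v_s$. The descended homomorphism sends this to $(e_{1,s}\otimes u_s)v_s$, and the trivial character sends that to
$$e_{1,s}\lambda_s\otimes u_s=e_{1,1}\otimes u_s.$$
So $d(\delta)$ is the identity class of $C^*(G)$. By naturality, $d(x\circ\delta)=x$ for every $x\in E^i(C^*(G))$.
\end{proof}

\begin{theorem}\label{thm:groups}
Let $G_0=\Z^6\rtimes SL_3(\Z)$ be the group of Example \ref{ex:G}. The cokernel of $\kappa_G$ maps onto a rational vector space of dimension $2^{\aleph_0}$ in each of the following cases:
\begin{enumerate}
\item[i.)] $G=G_0$ and $i=1$;
\item[ii.)] $G=G_0\times\Z$ and $i=0,1$;
\item[iii.)] $G$ is a suitable word-hyperbolic group and $i=0,1$.
\end{enumerate}
\end{theorem}

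\begin{proof}
By Lemma \ref{lem:descent}, it is enough to prove the corresponding statements for $\kappa:K^i(C^*(G))\to E^i(C^*(G))$.

Case i.) is Theorem \ref{thm:coker} applied to Example \ref{ex:G}.

For case ii.), put $A=C^*(G_0)$. The extension
$$0\to SA\to C^*(G_0\times\Z)\to A\to0$$
splits. By Bott periodicity, the comparison map for $C^*(G_0\times\Z)$ in either degree is the direct sum of the comparison maps for $A$ in degrees $0$ and $1$.

For case iii.) we use the theorem of Belegradek and Osin \cite{BO}. It states that for any finitely presented group $G_1$ and any non-elementary hyperbolic group $\Lambda$ there is an exact sequence
$$1\to K\to G\to G_1\to1$$
in which $G$ is hyperbolic and $K$ is a quotient of $\Lambda$. Take $G_1=G_0\times\Z$, and let $\Lambda$ be a cocompact lattice in $Sp(2,1)$. Then $K$ has property (T). Since $K$ is normal, its Kazhdan projection $p_K$ is central in $C^*(G)$, and $p_KC^*(G)\cong C^*(G_1)$. So $C^*(G_1)$ is a direct summand of $C^*(G)$, and case ii.) applies.
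\end{proof}

Our method leaves two questions open. It does not decide whether $K^*(A)\cong E^*(A)$ for every \emph{exact} $C^*$-algebra $A$, nor whether $\kappa_G$ can fail to be injective.

\end{document}
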